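\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{matingtheorem}{Mating Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ovl}{\overline}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{The Mating Theorem for the Main Molecule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every hyperbolic quadratic polynomial on the main molecule of the Mandelbrot set can be mated with every quadratic polynomial that has connected Julia set and lies outside the conjugate limb. The second polynomial may have a recurrent critical point, and its Julia set need not be locally connected.
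\end{abstract}

\maketitle

\section{Introduction}

To mate two polynomials, one glues their filled Julia sets along external rays with opposite angles and tries to realize the result as a rational map. In degree two there is a visible obstruction: if the parameters lie in conjugate limbs of the Mandelbrot set $\MM$, then the rays landing at the $\alpha$-fixed points close up into loops. The mating conjecture, which goes back to Douady and Hubbard (see \cite{Mi2}), predicts that there is no other obstruction. This is a theorem for postcritically finite polynomials \cite{Re,Sh,Ta} and for geometrically finite ones \cite{HT}.

Much less is known when a critical point is recurrent. Siegel polynomials of bounded type have been mated with each other \cite{YZ} and with parabolic polynomials \cite{FY}. Wittner \cite{Wi} and Luo \cite{Lu} studied the problem with one factor fixed, hyperbolic and star-like. When this factor is the basilica $z^2-1$, matings were constructed by Aspenberg and Yampolsky \cite{AY} for non-renormalizable polynomials, by Yang \cite{Ya} for Siegel polynomials of bounded type, and in greater generality by Dudko \cite{D2}. We know of no comparable result, with a complete proof, for another fixed factor outside the main cardioid.

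A hyperbolic polynomial lies on the \emph{main molecule} if its hyperbolic component is reached from the main cardioid by finitely many satellite bifurcations. This includes all rabbits and all components of the period doubling cascade. We prove the conjecture whenever one factor is of this kind.

\begin{matingtheorem}
Let $R$ be a hyperbolic quadratic polynomial on the main molecule, and let $f(z)=z^2+c$ with $c\in\MM$. If $f$ and $R$ do not lie in conjugate limbs, then there is a quadratic rational map that is a mating of $f$ and $R$.
\end{matingtheorem}

Since $J_f$ may fail to be locally connected, we have to say what a mating is. We follow the idea of mating with a lamination from \cite{D2}. Write $\gamma_f(\theta)$ for the landing point of the ray of angle $\theta$, if it lands, and $I_f(\theta)$ for its impression. Every point of $J_R$ at which several rays land is an iterated preimage of one of finitely many periodic points. Hence there is a smallest equivalence relation $\sim_R$ on $K_f$ with
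\[
\gamma_f(\theta)\sim_R\gamma_f(\theta')\quad\text{whenever }\theta\ne\theta'\text{ and }\gamma_R(-\theta)=\gamma_R(-\theta'),
\]
and it involves only rational angles.

\begin{definition}\label{def:mating}
A quadratic rational map $g$ is a \textbf{mating} of $f$ and $R$ if there are maps $\zeta\colon K_f\to\Ch$ and $\xi\colon\intr K_R\to\Ch$ such that
\begin{itemize}
\item[(M1)] $\zeta$ is continuous and holomorphic in $\intr K_f$, its fibers are the classes of $\sim_R$, and $\zeta\circ f=g\circ\zeta$;
\item[(M2)] $\xi$ is a conformal isomorphism onto $\Ch\sm\zeta(K_f)$, and $\xi\circ R=g\circ\xi$;
\item[(M3)] if $x_n\to x\in J_R$, then each limit point of $\xi(x_n)$ lies in $\zeta(I_f(\theta))$ for some $\theta$ with $\gamma_R(-\theta)=x$.
\end{itemize}
\end{definition}

Our main tool is the alternative between \emph{simple} and \emph{unsimple} orbits from Dudko's proof of the Decoration Theorem \cite{D1}, a theorem also proved by Petersen and Roesch \cite{PR}. There each decoration is surrounded by a pull-back of an annulus from one of two controlled families. The family is chosen according to whether the orbit of the decoration returns to a certain piece. Here the decorations are trees in the dynamical plane that have to be collapsed.

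\medskip

\noindent\textbf{Remark.} If $J_f$ is locally connected, then (M1) and (M3) show that $\xi(\gamma_R(-\theta)):=\zeta(\gamma_f(\theta))$ extends $\xi$ continuously to $K_R$. The pair $(\zeta,\xi)$ then identifies exactly the ray equivalent points. So $g$ is a conformal mating in the usual sense.

\medskip

\noindent\textbf{Remark.} We do not treat factors $R$ outside the main molecule, and we claim neither uniqueness of $g$ nor continuity in $c$.

\subsection{Terminology and Notation}

A \emph{pull-back} of \emph{depth} $n\ge0$ of an open set $U$ under a map $g$ is a component of $g^{-n}(U)$. We say that the pull-backs of $U$ \emph{shrink} if their diameters tend to zero as the depth tends to infinity. We put $L(U)=\bigcup_{n\ge0}g^{-n}(U)$. A \emph{Jordan neighborhood} of a finite union of disjoint trees is a union of Jordan domains with disjoint closures, one around each tree. A point of $J_R$ is \emph{uniaccessible} if only one ray lands there.

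\subsection{Outline of the paper}

We proceed one satellite bifurcation at a time. Each step collapses a cycle of invariant stars in an attracting basin, together with all their preimages. Section~\ref{sec:stars} describes a model for this surgery. The stars are those of Petersen \cite{Pe}, and the model is a form of Timorin's regluing \cite{Ti}. Its invariant complex structure has unbounded dilatation near every preimage of a star, and the free critical orbit may accumulate there.

In Section~\ref{sec:comb} we use the simple and unsimple cases to cover the region of large dilatation by disks of bounded degree. The squares of their diameters have a finite sum.

In Section~\ref{sec:proof} this cover gives an inequality in which the capacity of one fundamental annulus appears on both sides. It bounds that capacity, and we deduce that the surgery converges. Controlling a degenerating deformation by annuli is the method of \cite{HT,CT}, and our length--area estimate is in the spirit of Schramm's transboundary extremal length \cite{Sc}. Finally we check that the surgery applies to matings, and conclude by induction.

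\section{Stars and the model map}\label{sec:stars}

Until the end of Section~\ref{sec:limit}, $g$ is a quadratic rational map without parabolic cycles. It has an attracting cycle of period $k$ and multiplier $r^ke^{2\pi ip/q}$, where $0<r<1$, $q\ge2$ and $\gcd(p,q)=1$. We assume that the basin $\BB$ of this cycle contains exactly one critical point. The other critical point is called $c_*$. Let $\iota$ be the involution with $g\circ\iota=g$.

\subsection{Periodic stars}

Let $\phi$ be the K\oe nigs coordinate on the immediate basin. Scale it on the $k$ components so that $g$ acts as multiplication by $r$ on $k-1$ of them and by $re^{2\pi ip/q}$ on the last. Then $v=-\phi^q$ satisfies
\[
v\circ g=\tau v,\qquad \tau=r^q,
\]
and this equation extends $v$ to $\BB$. Normalize $\phi$ so that $v=-2$ at the critical point. In each component of the immediate basin, the local inverse of $\phi$ at the periodic point then extends univalently to $\{w\colon -w^q\notin(-\infty,-2]\}$.

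Put $\Delta=\D\cup\{\operatorname{Re}v>0\}$, and let $\Omega$ be the union of the images of $\{w\colon -w^q\in\Delta\}$ under these $k$ branches. Then $g$ maps $\Omega$ injectively into itself, so $\Omega\cap\iota(\Omega)=\emptyset$.

The part of $\Omega$ where $v\in[0,\infty)$ consists of $k$ \emph{stars} with $q$ \emph{arms} each. The arms are periodic. Hence they land at periodic points, which are repelling because $g$ has no parabolic cycles (the argument is that of \cite[\S18]{Mi3}). Let $X$ be the set of landing points and $S$ the union of $X$ and the stars. Points of $\Omega$ with large $v$ are at bounded hyperbolic distance from an arm, so $\ovl\Omega\cap J_g=X$. Put
\[
Y=\iota(S),\qquad \Sigma=\bigcup_{n\ge0}g^{-n}(S).
\]
Since $X\cap\iota(X)=\emptyset$, the set $Y$ is disjoint from $\ovl\Omega$. We have $v\ge0$ on $\Sigma\cap\BB$, so the attracted critical orbit avoids $\Sigma$.

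\begin{definition}
The map $g$ is \textbf{admissible} if
\begin{itemize}
\item[(A1)] $S$ contains no simple closed curve;
\item[(A2)] $c_*\notin\Sigma$;
\item[(A3)] $Y$ has a neighborhood whose pull-backs shrink.
\end{itemize}
\end{definition}

Under (A1) and (A2), the components of the sets $S$ and $g^{-n}(Y)$, $n\ge0$, are pairwise disjoint finite trees, and $g$ maps each of them homeomorphically onto another or onto itself. Their union is $\Sigma$. We call them \emph{the trees} of $g$.

\subsection{The model}

The set $\Omega\sm S$ has $kq$ components $\Omega_s$, $s\in\mathbb Z/kq$, which we label so that $g(\Omega_s)\subset\Omega_{s+1}$. The function $v$ maps each of them conformally onto $\Delta\sm[0,\infty)$. We now close up the slit.

Fix an orientation preserving diffeomorphism $h\colon\C\sm[0,\infty)\to\C$ that is the identity outside
\[
\Delta_1=\{|v|\le\tau/2\}\cup\{|\arg v|\le\pi/4\}.
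\]
Then $H_s=h\circ v$ is a diffeomorphism from $\Omega_s$ onto $\Delta$. Define $F\colon\Ch\sm S\to\Ch$ by
\[
F=H_{s+1}^{-1}\circ(\tau H_s)\ \text{ on }\Omega_s,\qquad F=g\ \text{ outside }\Omega .
\]
On $\Omega$ the maps $F$ and $g$ agree wherever $\tau v\notin\Delta_1$, and in particular near $\partial\Omega\sm X$. So $F$ is locally quasiregular.

Let $\mu$ be the Beltrami coefficient of $H_s$ on $\Omega_s$. We \emph{spread} it: on $\BB\sm\Omega$ it is pulled back by the first entry map to $\Omega$, and outside $\BB$ it is zero. Then $\mu$ is $F$-invariant. On $\Omega$ its dilatation is bounded outside every neighborhood of $S$.

\begin{lemma}[The stars repel]\label{lem:repel}
There is a continuous branch $\Psi$ of $F^{-1}$ on a punctured neighborhood of $S$ such that $\Psi\circ F=\operatorname{id}$ near $S$. Its iterates are defined near $S$ and converge uniformly to $S$. If $z$ tends to a component $T$ of $S$, then $F(z)$ tends to $g(T)$.
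\end{lemma}

\begin{proof}
Points of $\Omega_s$ tend to $S$ exactly when $H_s\to\infty$. Points outside $\Omega$ tend to $S$ exactly when they tend to $X$. For points of the first kind put $\Psi=H_{s-1}^{-1}\circ(H_s/\tau)$. For points of the second kind let $\Psi$ be the local inverse of $g$ along the repelling cycles $X$; its values stay outside the forward invariant set $\Omega$. Near $\partial\Omega$ both formulas give the local inverse of $g$. All claims follow from these formulas.
\end{proof}

\begin{theorem}[Collapsing the Stars]\label{thm:collapse}
If $g$ is admissible, then there are a quadratic rational map $g'$ and a continuous surjection $\Pi\colon\Ch\to\Ch$ such that
\begin{enumerate}
\item the fibers of $\Pi$ are the trees of $g$ and the single points outside $\Sigma$;
\item $\Pi\circ F=g'\circ\Pi$ outside $S$, and $\Pi\circ g=g'\circ\Pi$ outside $\Omega$;
\item $\Pi$ is conformal outside $\ovl\BB$, and it is locally quasiconformal with Beltrami coefficient $\mu$ on $\BB\sm\Sigma$.
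\end{enumerate}
In particular, $\Pi(\BB\sm\Sigma)$ is the basin of an attracting cycle of $g'$ of period $kq$.
\end{theorem}

The proof is completed in Section~\ref{sec:limit}.

\section{The Covering Construction}\label{sec:comb}

Let $g$ be admissible. We conjugate it so that $\infty\in\Omega\sm S$, and use Euclidean distances and areas.

\subsection{Nice neighborhoods}

Choose a Jordan neighborhood $\widehat U$ of $Y$ whose pull-backs shrink. We take it so small that its closure avoids $\ovl\Omega$ and the attracted critical orbit. If the orbit of $c_*$ does not accumulate on $Y$, we make $\widehat U$ avoid that orbit too.

All pull-backs of $\widehat U$ are disjoint from $\Omega$, so they lie in a bounded set. None contains both critical values, so by induction they are simply connected. Their closures avoid $S$, and for positive depth they also avoid $Y$. Since the pull-backs shrink, we get the following.
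\begin{itemize}
\item[($*$)] A pull-back of $\widehat U$ that comes close enough to $S$ lies in any prescribed neighborhood of $S$. The same holds for $Y$ and pull-backs of positive depth.
\end{itemize}

Let $N_0$ be a small Jordan neighborhood of $S$, and let $U_0$ be the part of $g^{-1}(N_0)$ around $Y$. We choose $N_0$ so that
\begin{itemize}
\item the iterates of $\Psi$ are defined on $\ovl{N_0}\sm S$, and $\infty\notin\ovl{N_0}$;
\item $g\colon U_0\to N_0$ is a conformal isomorphism, and $g^{-1}(N_0)\sm U_0$ is disjoint from $\iota(\Omega)$;
\item $U_0\Subset\widehat U$, and every pull-back of $\widehat U$ of positive depth that meets $\ovl{U_0}$ lies in $\widehat U$.
\end{itemize}
Fix a Jordan neighborhood $N_1\Subset N_0$ of $S$, and for $i\ge1$ put
\[
N_{i+1}=S\cup\Psi^l(N_i\sm S),\qquad U_i=U_0\cap g^{-1}(N_i).
\]
We take $l$ so large that $N_2\Subset N_1$ and no pull-back of $\widehat U$ meets both $\ovl{N_2}$ and $\Ch\sm N_1$. The $N_i$ are nested Jordan neighborhoods with intersection $S$. We call $N_1\sm\ovl{N_2}$ the \emph{fundamental annulus}, although it may have several components.

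An open set $V\supset Y$ is \emph{nice} if every pull-back of $U_0$ of positive depth that meets $V$ is contained in $V$. The following construction is due to Rivera-Letelier \cite{RL}.

\begin{lemma}
Every neighborhood of $Y$ contains a nice set.
\end{lemma}

\begin{proof}
We show by induction on $n$ that a path in $\bigcup_{t\le n}g^{-t}(U_0)$ which meets $U_0$ lies in $\widehat U$. Let $z\notin\ovl{U_0}$ be a point of the path, and let $\eta$ be a subpath from $z$ to the first point of $\ovl{U_0}$. Let $t\ge1$ be minimal such that $\eta$ meets $g^{-t}(U_0)$. The induction hypothesis applies to $g^t(\eta)$. So $\eta$ lies in a pull-back of $\widehat U$ of depth $t$. This pull-back meets $\ovl{U_0}$, hence $z\in\widehat U$.

Now let $E$ be a component of $\bigcup_{t\ge1}g^{-t}(U_0)$, and let $t\ge1$ be minimal such that $E$ meets $g^{-t}(U_0)$. By the above, $g^t(E)\subset\widehat U$. Take a small neighborhood of $Y$ and add all components $E$ that meet it. The result is nice, and it is as small as we wish by ($*$).
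\end{proof}

We need two estimates for maps of bounded degree.

\begin{lemma}\label{lem:dist}
Let $O'\Subset O$ be Jordan domains, and let $O''\subset O'$ be open and non-empty. Let $W\subset\C$ be bounded and simply connected, and let $\Phi\colon W\to O$ be a proper holomorphic map of degree at most $D$. Then each component $Q$ of $\Phi^{-1}(O')$ satisfies
\[
\diam Q\le C\dist(Q,\partial W),\qquad (\diam Q)^2\le C\area\bigl(Q\cap\Phi^{-1}(O'')\bigr),
\]
where $C$ depends only on $O$, $O'$, $O''$ and $D$.
\end{lemma}

\begin{proof}
The hyperbolic diameter of $Q$ in $W$ is bounded in terms of these data (see \cite[\S2]{CJY}). Fix a point of $O''$ and a preimage of it in $Q$. By the Schwarz lemma, a hyperbolic disk of definite radius around this preimage is mapped into $O''$. Now apply the Koebe distortion theorem.
\end{proof}

\subsection{Simple and unsimple points}

Fix a nice set $V_*\subset U_2$ once and for all. Let $m_*$ be the first entry time of $c_*$ into $V_*$. If there is none, then the orbit of $c_*$ avoids $\widehat U$, and we put $m_*=0$. Set $D_*=2^{m_*+2}$.

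Consider a nice set $V\subset V_*$, an index $i\ge1$ with $U_i\subset V$, and an index $j\ge i+2$. Let $x\in L(U_j)$, and let $n_1\ge0$ be its first entry time into $V$. The point $x$ is
\begin{description}
\item[simple] if $g^{n_1}(x)\in U_j$;
\item[unsimple] otherwise. Then its orbit comes back to $V$ later.
\end{description}

To $x$ we attach a depth $n$, a domain $W\ni x$, a \emph{collar} $Q$ with $x\in Q\Subset W$, and a \emph{core} in $Q$.

If $x$ is simple, then $n=n_1$. The sets $W$ and $Q$ are the pull-backs of $U_i$ and $U_{i+1}$ of depth $n$ that contain $x$. The core is $Q\cap g^{-n}(\ovl{U_j})$.

If $x$ is unsimple, then $n$ is the first time after $n_1$ with $g^n(x)\in V_*$. The sets $W$ and $Q$ are the pull-backs of $U_0$ and $U_1$ of depth $n$ that contain $x$. The core is $Q\cap g^{-n}(\ovl{U_2})$.

In both cases the \emph{marker} of $Q$ is $Q\cap g^{-n-1}(\Omega)$. Different points may give the same collar, which we count once.

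\begin{proposition}[The Cover]\label{prop:cover}
The cores cover $L(U_j)$, and the following hold.
\begin{enumerate}
\item $g^{n_1}(W)\subset V$; in particular $W\subset L(V)$.
\item The degree of $g^n|_W$ is at most $2$ in the simple case and at most $D_*$ in the unsimple case.
\item The markers of the simple collars are pairwise disjoint, and so are those of the unsimple collars. All markers lie in $L(V)\cap\BB$.
\item $\diam Q\le C\dist(Q,\partial W)$, and $(\diam Q)^2$ is at most $C$ times the area of the marker. For simple collars $C=C(i)$ depends on $i$. For unsimple collars $C=C_*$ is independent of $V$, $i$ and $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
The point $x$ lies in its core. Put $W_t=g^t(W)$. For $t<n$ this set lies in a pull-back of $U_0$ of positive depth, so it is contained in any nice set that it meets. Hence $W_t\cap V=\emptyset$ for $t<n_1$. Also $W_{n_1}\subset V$: in the simple case because $U_i\subset V$, and in the unsimple case because $n_1<n$. This proves (1).

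Suppose that $c_*\in W_t\cap W_{t'}$ with $t<t'<n_1$. Then $g^{n_1-t'}(c_*)$ lies both in $W_{n_1}\subset V$ and in $W_{n_1-(t'-t)}$, which is impossible. The other critical point lies in no $W_t$. So $g^{n_1}|_W$ has degree at most $2$, which settles the simple case of (2).

In the unsimple case, $W_t\cap V_*=\emptyset$ for $n_1<t<n$. If $c_*\in W_t$ for such a $t$, then the orbit of $c_*$ meets $U_0$, so $g^{m_*}(c_*)\in V_*$. This forces $t\ge n-m_*$. So $c_*$ lies in at most $m_*+1$ of the sets $W_{n_1},\dots,W_{n-1}$, and (2) follows.

For a point of the marker, $n+1$ is the first entry time into $\Omega$. So the point determines $n$. Distinct collars of the same kind and depth are disjoint, which proves (3). Claim (4) is Lemma~\ref{lem:dist} for $g^{n+1}|_W$, since every component of every $N_i$ meets $\Omega$.
\end{proof}

The orbit of a point of $\BB\sm\Sigma$ stays at positive distance from $Y$, and $\Sigma$ has zero area. Therefore
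\begin{equation}\label{eq:area}
a(V):=\area\bigl(L(V)\cap\BB\bigr)\longrightarrow0\qquad\text{as $V$ shrinks to $Y$.}
\end{equation}

\section{Proof of the Theorems}\label{sec:proof}

\subsection{The fundamental annulus}

We truncate $\mu$ as follows. Let $\mu_m$ be equal to $\mu$ on $\Omega\sm N_m$ and to $0$ on $\Omega\cap N_m$, and spread it as before. Let $\kappa_m(z)$ be its dilatation; this is a bounded function. Let $\Pi_m$ be the quasiconformal homeomorphism with Beltrami coefficient $\mu_m$ that fixes three given points outside $\Sigma$.

For disjoint compact sets $E_0$ and $E_1$, let $\capa_m(E_0,E_1)$ be the modulus of the family of curves joining $\Pi_m(E_0)$ to $\Pi_m(E_1)$. For a ring domain, $\capa_m$ refers to its two complementary components. For a collar $Q$, let $\capa_m(Q)$ refer to its core and $\Ch\sm Q$. Put
\[
M_m=\capa_m(\ovl{N_2},\Ch\sm N_1)<\infty .
\]
The truncations have three properties.
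\begin{itemize}
\item[(T1)] The map $g$ preserves $\mu_m$ at points outside $\Omega$. Outside any given neighborhood of $S$, the map $F$ preserves $\mu_m$ for all large $m$.
\item[(T2)] For each $j$, the functions $\kappa_m$ are uniformly bounded outside $N_j\cup L(U_j)$.
\item[(T3)] For $1\le i<j$ and all large $m$, we have $\capa_m(\ovl{N_j},\Ch\sm N_i)\le M_m/(j-i)$.
\end{itemize}
Property (T1) holds by construction. For (T2), note that $\mu|_\Omega$ is supported in $g(\Omega)$, because $\Delta_1\subset\tau\Delta$. An orbit that first enters $\Omega$ at a point of $g(\Omega)\cap N_j$ comes from $\iota(\Omega)$, and hence from $U_j$. For (T3), observe that by (T1) each of the sets $N_t\sm\ovl{N_{t+1}}$, $i\le t<j$, has capacity $M_m$ for large $m$. Now average their extremal metrics.

By (T1), the map $g^{n+1}$ preserves $\mu_m$ on each collar. Pulling back metrics and using Proposition~\ref{prop:cover}(2), we obtain for all $m\ge m(j)$
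\begin{equation}\label{eq:collar}
\capa_m(Q)\le
\begin{cases}
2M_m/(j-i-1)&\text{if $Q$ is simple,}\\
D_*M_m&\text{if $Q$ is unsimple.}
\end{cases}
\end{equation}

\begin{lemma}[Crossing the collars]\label{lem:energy}
Fix $V$, $i$ and $j$. Let $E_0$ and $E_1$ be disjoint compact sets such that no collar meets both, and put $A=\Ch\sm(E_0\cup E_1)$. Let $u$ be a Lipschitz function with $u=0$ on $E_0$ and $u=1$ on $E_1$. Then
\begin{multline*}
\capa_m(E_0,E_1)^{1/2}\le\Bigl(\int_{A\sm L(U_j)}\kappa_m|\nabla u|^2\Bigr)^{1/2}\\
+5\Lip(u)\Bigl(\sum_{Q\cap A\neq\emptyset}\capa_m(Q)(\diam Q)^2\Bigr)^{1/2}.
\end{multline*}
\end{lemma}

\begin{proof}
We measure lengths, areas and gradients in the coordinate $\Pi_m$, but diameters and $\Lip(u)$ in the original coordinate. For each collar let $\rho_Q$ be a metric supported on $Q$ that is admissible for $\capa_m(Q)$. Put
\[
\rho=|\nabla u|\,\mathbf 1_{A\sm L(U_j)}+5\Lip(u)\sup_{Q\cap A\ne\emptyset}(\diam Q)\,\rho_Q .
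\]
If the $\rho_Q$ are close to extremal, then $\|\rho\|_2$ is at most the right-hand side of the lemma, up to an arbitrarily small error. It remains to check that $\rho$ is admissible.

Let $\eta$ be a curve that joins $E_0$ to $E_1$ through $A$. By Fuglede's theorem, after discarding a family of modulus zero we may assume that $u$ is absolutely continuous along $\eta$, with derivative bounded by $|\nabla u|$. So the linear measure of $u(\eta\sm L(U_j))$ is at most the length of $\eta$ for the first term of $\rho$.

Consider the collars whose cores meet $\eta\cap A$. By the Vitali covering argument there are pairwise disjoint collars $Q_1,Q_2,\dots$ among them, such that each of the others meets some $Q_s$ and has diameter at most $2\diam Q_s$. Hence $u(\eta\cap L(U_j))$ has measure at most $5\Lip(u)\sum_s\diam Q_s$. The curve $\eta$ meets the core of $Q_s$ and is not contained in $Q_s$, so $\int_\eta\rho_{Q_s}\ge1$. Since the $Q_s$ are disjoint, the length of $\eta$ for the second term of $\rho$ is at least $5\Lip(u)\sum_s\diam Q_s$. As $u(\eta)\supset[0,1]$, we get $\int_\eta\rho\ge1$.
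\end{proof}

\begin{proposition}[Uniform modulus]\label{prop:bound}
The sequence $M_m$ is bounded.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:energy} with $E_0=\ovl{N_2}$, $E_1=\Ch\sm N_1$ and a fixed function $u$. By the choice of $l$, no collar meets both sets. By (T2), the first term is at most a constant $B(j)$. By \eqref{eq:collar} and Proposition~\ref{prop:cover}, for $m\ge m(j)$ we have
\[
M_m^{1/2}\le B(j)+5\Lip(u)\Bigl(\Bigl(C_*D_*+\frac{2C(i)}{j-i-1}\Bigr)a(V)\Bigr)^{1/2}M_m^{1/2}.
\]
The constants $C_*$ and $D_*$ do not depend on $V$. So by \eqref{eq:area} we can choose $V$, then $i$, and then $j$, so that the factor in front of $M_m^{1/2}$ is at most $1/2$. Since $M_m$ is finite, $M_m\le4B(j)^2$.
\end{proof}

\subsection{Passing to the limit}\label{sec:limit}

By a \emph{class} we mean a tree of $g$ or a point outside $\Sigma$.

\begin{lemma}\label{lem:rings}
Every class is surrounded by a sequence of rings $A_1,A_2,\dots$ that shrink to it and satisfy $\sup_s\limsup_m\capa_m(A_s)<\infty$.
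\end{lemma}

\begin{proof}
For a component of $S$, take the components of $N_t\sm\ovl{N_{t+1}}$ around it and use Proposition~\ref{prop:bound}. For any other tree, pull these rings back. For large $t$ the pull-back is univalent, and it preserves $\mu_m$.

Let $x\notin\Sigma$, and suppose first that $x\in L(V)$ for every nice $V$. Given $V$, the point $x$ is unsimple for all large $j$. Let $Q$ be its collar and $Q'\subset Q$ the pull-back of $U_2$ of the same depth that contains $x$. The ring $Q\sm\ovl{Q'}$ has capacity at most $D_*M_m$. Moreover $(\diam Q)^2\le C_*a(V)$, which tends to zero as $V$ shrinks.

Suppose now that $x\notin L(V)$ for some nice $V\subset V_*$. Choose $i$ and $j$ with $x\notin\ovl{N_j}$. The case $x=\infty$ follows from (T2), so let $x\in\C$. By Proposition~\ref{prop:cover}(1) and (4), every collar satisfies $\diam Q\le C\dist(Q,x)$. Therefore no collar meets both complementary components of the ring
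\[
A=\{t<|z-x|<(C+2)t\},
\]
and the collars that meet $A$ lie within distance $O(t)$ of $x$. Their markers overlap at most twice, so the sum of their squared diameters is $O(t^2)$. Apply Lemma~\ref{lem:energy} with $\Lip(u)\le1/t$. By (T2), \eqref{eq:collar} and Proposition~\ref{prop:bound}, the capacity $\capa_m(A)$ is bounded uniformly for small $t$ and large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
By Lemma~\ref{lem:rings} and the Gr\"otzsch inequality, each class has a neighborhood that is separated from two of the normalization points by a ring of arbitrarily large $\mu_m$-modulus, for all large $m$. So the $\Pi_m$ are equicontinuous in the spherical metric. A subsequence converges uniformly to a continuous surjection $\Pi$ that is constant on each class.

We show that $\Pi$ separates classes. Suppose that two distinct classes have the same image $w$. Choose two normalization points $b_0,b_1\ne w$. By (A3) the diameters of the trees tend to zero. So by Moore's theorem, the quotient of $\Ch$ by the classes is a sphere. In this sphere, join the first class to $b_0$ and the second to $b_1$ by disjoint arcs. Their preimages are continua $E_0$ and $E_1$, and no tree meets both.

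For large $t$, no pull-back of $U_t$ meets both $E_0$ and $E_1$: those of large depth are small, and each of the others is close to a tree. If $V\subset U_t$, then by Proposition~\ref{prop:cover}(1) no collar meets both. Apply Lemma~\ref{lem:energy} with a smooth function $u$ that is locally constant near $S$. It shows that $\capa_m(E_0,E_1)$ is bounded. On the other hand, the continua $\Pi_m(E_0)$ and $\Pi_m(E_1)$ have diameters bounded below, and along the subsequence their distance tends to zero. This forces the capacity to tend to infinity, a contradiction. Thus (1) holds.

On a compact subset of the open set $\BB\sm\Sigma$ we have $\mu_m=\mu$ for large $m$. Outside $\BB$ we have $\mu_m=0$. This gives (3).

By (1) and Lemma~\ref{lem:repel}, the map $F$ induces a continuous map $g'$ of the sphere that satisfies (2). The maps $\Pi_m\circ F\circ\Pi_m^{-1}$ converge to $g'$ locally uniformly outside the finite set $\Pi(S)$. By (T1), they are holomorphic near any given point outside $\Pi(S)$ for large $m$. So $g'$ is holomorphic outside $\Pi(S)$, and hence rational. It has degree two, as $F$ does.

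Finally, the points $H_s^{-1}(0)$ form a cycle of $F$ of period $kq$ that attracts exactly $\BB\sm\Sigma$.
\end{proof}

\subsection{Matings are admissible}

If $f$ is geometrically finite, the Mating Theorem is contained in the theorem of Ha\"issinsky and Tan \cite{HT}: two geometrically finite quadratic polynomials with connected Julia sets have a conformal mating unless they lie in conjugate limbs. From now on $f$ is not geometrically finite. Then one of two cases occurs.

\smallskip
\noindent\textbf{Case I:} $f$ is infinitely renormalizable, or it has an irrationally neutral cycle. \emph{Then the closure of the critical orbit contains no repelling periodic point.}

For infinitely renormalizable maps this is \cite[Theorem 8.1]{Mc}. For a neutral fixed point $\alpha$ it is a theorem of Dudko and Lyubich \cite[Theorem 1.2 and \S1.2(VI)]{DL}, see also \cite{DLL}. They show that the critical orbit lies in a compact invariant union of arcs issuing from $\alpha$. The arcs are otherwise disjoint, and they are permuted as by an irrational rotation. A neutral cycle of higher period reduces to this by straightening its renormalization.

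\smallskip
\noindent\textbf{Case II:} $f$ is at most finitely renormalizable and all its cycles are repelling. \emph{Then there is a finite union $Z$ of cycles such that every non-degenerate continuum in $K_f$ meets $\bigcup_nf^{-n}(Z)$.}

This is Yoccoz's theorem that puzzle pieces shrink to points \cite{Hu}, applied to $f$ and its successive renormalizations; see also \cite{KvS}.

\smallskip
We carry one more property through the induction. Call an arc that lands at $x\in J_R$ \emph{eventually periodic} if two different iterates of it have the same germ at their endpoints.
\begin{itemize}
\item[(M4)] The fibers of $\zeta$ are finite. If an eventually periodic arc $\eta\subset\intr K_R$ lands at a uniaccessible point $\gamma_R(-\theta)$, then $\xi(\eta)$ lands at $\zeta(\gamma_f(\theta))$.
\end{itemize}

Suppose that the attracting cycle of $R$ has multiplier $\frac12e^{2\pi ip/q}$. We mark the objects of Section~\ref{sec:stars} for $R$ by a subscript. The $q$ arms of a periodic star of $R$ land at the points of the cycle with rotation number $p/q$ on the boundary of their Fatou component. These points are not iterated preimages of the root of the component, so they are uniaccessible. Hence every tree of $R$ is a single closed star.

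Let $R'$ be a polynomial in the satellite component with internal angle $p/q$. By the description of tuning \cite{Do},
\begin{equation}\label{eq:tuning}
\parbox{0.8\textwidth}{$\gamma_{R'}(\theta)=\gamma_{R'}(\theta')$ if and only if $\gamma_R(\theta)$ and $\gamma_R(\theta')$ are equal or are endpoints of the same tree of $R$.}
\end{equation}

\begin{proposition}\label{prop:adm}
Let $g$ be a mating of $f$ and $R$ that satisfies (M4), and suppose that $f$ and $R'$ do not lie in conjugate limbs. Then $g$ is admissible. The polynomial $R$ is admissible as well.
\end{proposition}

\begin{proof}
The basin $\BB=\xi(\intr K_R)$ contains one critical point, and the other is $c_*=\zeta(0)$. The critical orbit of $f$ does not converge to a finite set, and $\zeta$ has finite fibers. So the orbit of $c_*$ does not converge to a cycle or land on one. Hence $g$ has no parabolic cycle, and (A2) holds. The stars of $g$ are the images under $\xi$ of those of $R$, and their endpoints are given by (M4).

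\emph{Property (A1).} Consider the graph with an edge from $\gamma_f(\theta)$ to $\gamma_{R'}(-\theta)$ for each periodic angle $\theta$. Suppose that $S$ contains a simple closed curve. It runs through arms with distinct angles $\theta_1,\theta_1',\dots,\theta_s,\theta_s'$, where
\[
\gamma_{R'}(-\theta_t)=\gamma_{R'}(-\theta_t'),\qquad \gamma_f(\theta_t')\sim_R\gamma_f(\theta_{t+1})\qquad(t\bmod s).
\]
The chains that realize $\sim_R$ do not use $\theta_1$, since $\gamma_R(-\theta_1)$ is uniaccessible. So the graph contains a closed path that uses the edge $\theta_1$ exactly once. All its angles have the same period $n$.

Let $c_0$ be the center of a hyperbolic component in the smallest wake of ray period $n$ that contains $c$. If there is no such wake, put $c_0=0$. Rays of period $n$ that land together for $f$ also land together for $z^2+c_0$, by \cite{Mi1}. So the formal mating of $z^2+c_0$ with the center of the component of $R'$ has a ray class that contains a Jordan curve. Its ray quotient is then not a sphere. But these two postcritically finite polynomials do not lie in conjugate limbs, so this contradicts \cite{Re,Sh,Ta}.

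\emph{Property (A3) in Case I.} The fiber of $\zeta$ over a point of $X$ consists of landing points of periodic rays, which are repelling. So the closure of the orbit of $c_*$ avoids $S$, and hence $Y$. Thus $Y$ has a Jordan neighborhood that avoids both critical orbits and $\ovl\Omega$, and all its pull-backs are univalent. For a smaller Jordan neighborhood, Lemma~\ref{lem:dist} and the disjointness of markers show that the squared diameters of the pull-backs have a finite sum. The same argument applies to $R$, whose second critical point is fixed at infinity.

\emph{Property (A3) in Case II.} We use the spherical metric, and put $K=\zeta(K_f)=\Ch\sm\BB$. Add to $Z$ the finitely many periodic points whose $\sim_R$-class is not a single point. Then $Z$ is a union of fibers of $\zeta$, and $\zeta$ is injective outside $\bigcup_nf^{-n}(Z)$. It follows that every non-degenerate continuum in $K$ has an iterated image that meets $\zeta(Z)$.

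Choose $\eps_0>0$ smaller than the distance from $K$ to the attracting cycle. Since the cycles in $Z$ are repelling, we may also assume that an orbit in $K$ which stays within $\eps_0$ of $\zeta(Z)$ lies in $\zeta(Z)$. Then every non-degenerate continuum that meets $K$ has an iterated image of diameter greater than $\eps_0$. (This is continuum-wise expansivity in the sense of Kato \cite{Ka}.) By compactness, for continua of diameter at least $\eps$ this happens within a time $n(\eps)$.

The image under $g$ of a continuum of diameter greater than $\eps_0$ has diameter bounded below. So the times at which the diameter exceeds $\eps_0$ recur with bounded gaps. Consequently there is a $\delta>0$, independent of $\eps$, such that all images after time $n(\eps)$ have diameter at least $\delta$. In other words, if a continuum meets $K$ and has diameter less than $\delta$, then the diameters of the components of its $n$-th preimage tend to zero uniformly.

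Write $Y$ as the union of finitely many such continua and finitely many compact trees in $\BB$. The latter avoid the closures of both critical orbits, so their preimages shrink as in Case I. Each tree of $g$ is a homeomorphic copy of a component of $Y$. Hence for some $n_0$ all components of $g^{-n_0}(Y)$ have diameter less than $\delta$. The same is then true for the closures of the pull-backs of depth $n_0$ of a small Jordan neighborhood of $Y$. These meet $K$, so the deeper pull-backs shrink.
\end{proof}

\subsection{The induction}

Call a hyperbolic polynomial $R$ on the main molecule \emph{good} if it has a mating with $f$ that satisfies (M4).

\begin{lemma}\label{lem:multiplier}
The polynomial $z^2$ is good. If $R$ is good, then so is every polynomial in its hyperbolic component.
\end{lemma}

\begin{proof}
For $R=z^2$ take $g=f$ and $\zeta=\operatorname{id}$, and let $\xi(z)$ be the point with B\"ottcher coordinate $1/z$. An eventually periodic arc in $\D$ stays at bounded hyperbolic distance from a radius, which gives (M4).

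Let $R_1$ be in the component of $R$. There is a quasiconformal map $\varphi$, conformal on the basin of infinity, such that $\varphi^{-1}\circ R_1\circ\varphi$ equals $R$ outside a compact subset of $\intr K_R$. Transfer this map and the Beltrami coefficient of $\varphi$ to $\BB$ by $\xi$. We obtain a quasiregular map with an invariant Beltrami coefficient, supported in $\BB$. If $\varphi_g$ straightens it, then $\varphi_g\circ\zeta$ and $\varphi_g\circ\xi\circ\varphi^{-1}$ satisfy (M1)--(M4) for $R_1$.
\end{proof}

\begin{proof}[Proof of the Mating Theorem]
All components along the chain of bifurcations, except the main cardioid, lie in the same limb. So by Lemma~\ref{lem:multiplier} it suffices to prove the following. Suppose that $R$ is good and has multiplier $\frac12e^{2\pi ip/q}$, and that its $p/q$-satellite component and $f$ do not lie in conjugate limbs. Then this component contains a good polynomial.

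Let $(g,\zeta,\xi)$ be the given mating. By Proposition~\ref{prop:adm}, Theorem~\ref{thm:collapse} applies to $g$ and to $R$. We use the same diffeomorphism $h$ for both, and obtain $(g',\Pi)$ and $(R',\Pi_R)$.

The map $\Pi_R$ is a conformal conjugacy on the basin of infinity. So we may normalize $R'$ as a polynomial $z^2+c'$, and then $\gamma_{R'}=\Pi_R\circ\gamma_R$. This polynomial is hyperbolic, with $\intr K_{R'}=\Pi_R(\intr K_R\sm\Sigma_R)$, and its rays land according to \eqref{eq:tuning}. A hyperbolic component is determined by this landing pattern, so $R'$ lies in the satellite component. Put
\[
\zeta'=\Pi\circ\zeta,\qquad \xi'=\Pi\circ\xi\circ\Pi_R^{-1}.
\]

\emph{(M1).} The set $\zeta(K_f)$ is disjoint from $\Omega$, and $\zeta(\intr K_f)$ is disjoint from $\ovl\BB$. So $\zeta'$ is a semiconjugacy from $f$ to $g'$ and is holomorphic in $\intr K_f$. Each tree of $g$ is a finite union of closed stars, whose endpoints are given by (M4). By \eqref{eq:tuning}, the fibers of $\zeta'$ are the classes of $\sim_{R'}$. They are finite.

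\emph{(M2).} The map $\xi$ carries $\Sigma_R$, $F_R$ and $\mu_R$ in $\intr K_R$ to $\Sigma$, $F$ and $\mu$ in $\BB$. So $\xi'$ is a conformal conjugacy onto $\Pi(\BB\sm\Sigma)=\Ch\sm\zeta'(K_f)$.

\emph{(M3).} Let $x_n'\to x'\in J_{R'}$. After passing to a subsequence, $x_n=\Pi_R^{-1}(x_n')$ converges to a point $x$ with $\Pi_R(x)=x'$. If $x\in J_R$, apply (M3) for $R$ and use $\gamma_{R'}=\Pi_R\circ\gamma_R$. Otherwise $x$ lies on a star. Let $\gamma_R(-\theta)$ be one of its endpoints. Then $\gamma_{R'}(-\theta)=x'$, and by (M4)
\[
\xi'(x_n')\to\Pi(\xi(x))=\zeta'(\gamma_f(\theta)).
\]

\emph{(M4).} Let an eventually periodic arc $\eta'\subset\intr K_{R'}$ land at a uniaccessible point $x'=\gamma_{R'}(-\theta)$. Then $x=\gamma_R(-\theta)$ is uniaccessible and lies on no tree. Its finite orbit avoids $\ovl{\Omega_R}$, so $F_R=R$ near this orbit. Hence $\eta=\Pi_R^{-1}(\eta')$ is an eventually periodic arc for $R$ that lands at $x$. By (M4) for $R$, the arc $\xi'(\eta')=\Pi(\xi(\eta))$ lands at $\zeta'(\gamma_f(\theta))$.

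Thus $R'$ is good, and the proof is complete.
\end{proof}

\end{document}
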